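\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cA}{\mathscr A}
\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cL}{\mathscr L}
\newcommand{\cM}{\mathscr M}
\newcommand{\cR}{\mathscr R}
\newcommand{\cV}{\mathscr V}
\newcommand{\cY}{\mathscr Y}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Nonlinear responses in bounded measurable media]{Nonlinear responses determine a medium with bounded measurable coefficients}
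\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a scalar semilinear wave equation in a three-dimensional body whose linear and nonlinear coefficients are only bounded and measurable, so that the interfaces are arbitrary. The nonlinearity is assumed to be asymptotic to a power which is not a polynomial. Examples are $u^2+\eta u|u|$ with $\eta\neq0$, and certain real analytic functions with leading term $u^2$. We prove that the response of four scalar channels in one small ball, recorded for all time, determines the shape of the body and all coefficients of an isotropic medium. If the anisotropy is piecewise continuous, the medium is determined up to a change of variables. The proof uses neither propagation of singularities nor unique continuation.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\R^3$ be a bounded connected Lipschitz domain. We study waves governed by the operator
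\[
P=\rho(x)\p_t^2-\nabla\cdot\sigma(x)\nabla ,
\]
where the function $\rho$ and the symmetric matrix $\sigma$ are measurable, $C^{-1}\le\rho\le C$ and $C^{-1}I\le\sigma\le CI$. Up to a positive factor, this covers the wave operator of a Riemannian metric, and also the acoustic operator with variable sound speed and density, for which $\sigma$ is a scalar.

Fix an open ball $\omega\subset\Omega$, however small. Put $q_0=|\omega|^{-1}\chi_\omega$ and $q_j=x^jq_0$ for $j=1,2,3$. Given a bounded signal $h=(h_0,\dots,h_3)$, consider the semilinear problem
\begin{equation}\label{eq}
\begin{gathered}
Pu+a(x)F(u)=\sum_{j=0}^3h_j(t)q_j(x)\quad\text{for } t>0,\ x\in\Omega,\\
n\cdot\sigma\nabla u=0\ \text{ on }\p\Omega,\qquad u=\p_tu=0\ \text{ at }t=0.
\end{gathered}
\end{equation}
Here $F$ is a given real function, and $a\in L^\infty(\Omega)$ is real and nonzero almost everywhere. We call $(\Omega,\rho,\sigma,a)$ a \emph{medium}. For as long as the solution exists we record the four numbers
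\[
\Lambda h(t)=\Big(\int_\omega q_j(x)u(t,x)\,dx\Big)_{j=0}^3 .
\]
These data are a small part of the source-to-solution map on $\omega$. The question is whether they determine the medium.

For $F(u)=u^2$, a known smooth linear part, and $a$ conormal to a hypersurface, de Hoop, Uhlmann and Wang \cite{HUW} showed that two waves meeting at the hypersurface generate a new wave. From it they recovered the location of the interface and the principal symbol of $a$. Their work belongs to the program begun by Kurylev, Lassas and Uhlmann \cite{KLU}, in which wave interactions are used to determine unknown coefficients. We refer to \cite{LUW,CLZ} for general nonlinearities, to \cite{HUW2,UZ} for elastic waves, and to \cite{Tz,NOT} for observations at a single point. All these works rely on high frequency solutions and assume a smooth principal part.

For linear equations with time-independent coefficients, the boundary control method \cite{BK} rests on Tataru's unique continuation theorem \cite{Ta}. Uniqueness has been extended to piecewise smooth media \cite{KK,CHKU}, and recently to a class of spaces containing Lipschitz Riemannian manifolds \cite{HL}. Below Lipschitz regularity, even an eigenfunction can have compact support \cite{Fi}. In three dimensions the full static Dirichlet-to-Neumann map determines a scalar $\sigma$ that is Lipschitz \cite{CR} or H\"older continuous of order $0.82$ \cite{Ho}. According to the preprint \cite{OAI}, it does not determine a bounded measurable one. We know of no published uniqueness theorem for a three-dimensional wave equation, linear or nonlinear, in which $\sigma$ is unknown and merely measurable.

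In this work we show that a nonlinearity can replace regularity. We assume that $F$ is locally Lipschitz, $F(0)=0$ and $|F'(s)|\le C(1+s^2)$. We also assume that there is a function
\[
F_0(s)=c_+s_+^p+c_-s_-^p,\qquad s_\pm=\max(\pm s,0),
\]
which is \emph{not a polynomial}, such that one of the following holds:
\begin{enumerate}
\item[(F1)] $1<p\le3$ and $F(s)=F_0(s)+o(|s|^p)$ as $s\to0$;
\item[(F2)] $0<p<1$ and $F(s)=F_0(s)+o(|s|^p)$ as $|s|\to\infty$.
\end{enumerate}
Our main result, Theorem \ref{main}, is that \emph{for scalar $\sigma$, the map $\Lambda$ determines $\Omega$, $\rho$, $\sigma$ and $a$}. Nothing is assumed about the discontinuities of the coefficients. Under (F1), arbitrarily small signals suffice. If $\sigma$ is a measurable multiple of a piecewise continuous matrix, the medium is determined up to a bi-Lipschitz change of variables fixing $\omega$, and this ambiguity is unavoidable.

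The motivation, as in \cite{HUW}, is nonlinear imaging of rocks. Such materials have interfaces on many scales, and their measured nonlinearity is often not analytic at zero amplitude \cite{GJ}. Condition (F1) covers scalar models of this behavior, such as the contact law $s_+^{3/2}$ and the law $s^2+\eta s|s|$ for any $\eta\ne0$. However, a singularity of $F$ is not needed. Condition (F2) allows $F(s)=s^2$ on any prescribed bounded interval. It also allows the real analytic function $s^2(1+s^2)^{-3/4}$, for which the higher order linearizations at zero already determine the medium; see Corollary \ref{analytic}. The method has limits. It does not cover the exact polynomial $F(s)=s^2$, it needs unbounded observation time, and it gives no stability estimate.

We compare two media by driving both with the same signal. Over long times a weak nonlinearity moves the pair of states in new directions, and by conservation of energy these directions form the graph of an isometry. Since $F_0$ is not a polynomial, the graph turns out to be closed under multiplication. This identifies a quotient of one medium with a quotient of the other, and a degree argument shows that the quotients are trivial.

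Several ideas are borrowed. The first step combines Krylov--Bogolyubov averaging \cite{BM} with the saturation method of control theory \cite{JK,AS}. The way we use non-polynomiality comes from \cite{LLPS}. A similar dichotomy occurs for $L^p$ isometries \cite{Ru}, and \cite{AlS} is a finite-dimensional identification theorem in the same spirit. The triviality of the quotients is an analogue of Newman's theorem on periodic maps \cite{Ne}, and its proof uses a volume comparison like that of Besicovitch \cite{Be}. The final passage from an operator to a change of variables is modeled on \cite{ABE}.

The plan is as follows. Section \ref{sec-lin} collects facts about the linear equation, and Section \ref{sec-well} treats well-posedness and scaling. In Section \ref{sec-res} we analyze the nonlinear responses of two media with the same data. In Section \ref{sec-quo} we rule out nontrivial quotients. The uniqueness theorem is stated and proved in Section \ref{sec-inv}.

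\section{The linear wave equation and slowly forced waves}\label{sec-lin}
Fix a medium. Let $d\mu=\rho\,dx$, and write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2=L^2(\Omega,\mu)$. We put
\[
\cE(u,v)=\int_\Omega\sigma\nabla u\cdot\nabla v\,dx,\qquad Q_j=q_j/\rho,\qquad\beta=a/\rho .
\]
Let $L_0$ be the self-adjoint operator of the form $\cE$ on $H^1=H^1(\Omega)$. To remove its kernel, we work with
\[
Lu=L_0u+\langle u,Q_0\rangle Q_0,\qquad D=L^{1/2}.
\]
Note that $L1=Q_0$. By the theorems of Poincar\'e and Rellich, $D$ is positive with compact inverse, and $\|Du\|$ is an equivalent norm on its domain $H^1$. We write $\lambda_0>0$ for the least eigenvalue of $D$, and $\Pi_\lambda$ for the orthogonal projection onto $\ker(D-\lambda)$, $\lambda\in\R$. The only elliptic regularity we need is the De Giorgi--Stampacchia bound
\begin{equation}\label{sup}
\|u\|_{L^\infty}\le C\|Lu\|,
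\end{equation}
see e.g.\ \cite{Ni}. In particular the eigenfunctions are bounded.

A function $w:\R\to L^2$ is almost periodic if it is a uniform limit of trigonometric polynomials. An example is $e^{-itD}z$. By Bohr's theorem, for each $\eta>0$ there is a length such that every interval of this length contains a time $T$ with $\|w(T)-w(0)\|<\eta$. The same holds for several such functions simultaneously. We define
\begin{equation}\label{mean}
\cM w=\lim_{T\to\infty}\frac1T\int_0^Te^{itD}w(t)\,dt,\qquad\text{so that}\quad\cM(e^{-i\lambda t}z)=\Pi_\lambda z .
\end{equation}
By approximation the limit exists for every almost periodic $w$, and $\|\cM w\|\le\sup_t\|w(t)\|$.

\begin{lemma}\label{cone}
Let $\cL$ be a closed convex cone in the complex space $L^2$ with $e^{-itD}\cL\subset\cL$ for $t\ge0$. Then $\cL$ is a complex subspace, invariant under all bounded functions of $D$.
\end{lemma}
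\begin{proof}
Let $\ell\in\cL$, $\lambda>0$ and $\alpha\in\R$. Since the spectrum of $D$ is positive,
\[
\tfrac12e^{i\alpha}\Pi_\lambda\ell=\lim_{T\to\infty}\frac1T\int_0^T\big(1+\cos(\lambda t+\alpha)\big)e^{-itD}\ell\,dt\in\cL .
\]
Thus all complex multiples of $\Pi_\lambda\ell$ lie in $\cL$, and we can sum over $\lambda$.
\end{proof}

For real $\nu$ with $|\nu|\le\lambda_0/2$, let $\psi_\nu=(L-\nu^2)^{-1}Q_0$. Then $v=e^{-i\nu t}\psi_\nu$ solves $\p_t^2v+Lv=e^{-i\nu t}Q_0$, and $\psi_0=1$. The next lemma says that a high power of such a wave can carry any frequency while being almost constant in space.

\begin{lemma}\label{clock}
For every $c\in\R$ we have $(\psi_{c/k})^k\to1$ in $L^\infty$ as $k\to\infty$.
\end{lemma}
\begin{proof}
Since $L1=Q_0$, we have $\psi_\nu=1+\nu^2(L-\nu^2)^{-1}1$. The operator $L(L-\nu^2)^{-1}$ has norm at most $4/3$. Hence $\|\psi_\nu-1\|_{L^\infty}\le C\nu^2$ by \eqref{sup}, and $k(c/k)^2\to0$.
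\end{proof}

\section{Well-posedness and scaling of the nonlinear equation}\label{sec-well}
Write $h\cdot Q=\sum_jh_jQ_j$. Equation \eqref{eq} means $\p_t^2u+L_0u+\beta F(u)=h\cdot Q$. We shall mostly use the modified equation
\begin{equation}\label{mod}
\p_t^2u+Lu+\beta F(u)=h\cdot Q .
\end{equation}
In terms of the \emph{state} $z=Du+i\p_tu\in L^2$, it reads
\[
\p_tz=-iDz+ih\cdot Q-i\beta F(D^{-1}\re z).
\]
Solutions are understood in the sense of Duhamel's formula.

\begin{prop}\label{well}
For bounded $h$ and any initial state, each of the equations \eqref{eq} and \eqref{mod} has a unique maximal solution $z\in C([0,T^*);L^2)$. If $T^*<\infty$, then $\|z(t)\|$ is unbounded. With $W(s)=\int_0^sF$, a solution of \eqref{mod} starting from rest satisfies
\begin{equation}\label{energy}
\tfrac12\|z(T)\|^2+\int\beta W(u(T))\,d\mu=\sum_{j=0}^3\int_0^Th_j(t)\,\p_t\langle u(t),Q_j\rangle\,dt .
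\end{equation}
\end{prop}
\begin{proof}
Since $H^1\subset L^6$ and $|F'(s)|\le C(1+s^2)$, the map $u\mapsto\beta F(u)$ from $H^1$ to $L^2$ is Lipschitz on bounded sets. So is the term $\langle u,Q_0\rangle Q_0$ by which the two equations differ. Picard iteration for $e^{itD}z$ gives the first two statements. The function $e^{itD}z$ is locally Lipschitz in $t$, and differentiating its norm gives $\p_t\frac12\|z\|^2=\langle\p_tu,h\cdot Q-\beta F(u)\rangle$. Also $\p_t\int\beta W(u)\,d\mu=\langle\p_tu,\beta F(u)\rangle$, because $u$ is $C^1$ in $L^2$ and continuous in $L^6$.
\end{proof}

Let $\eps_*=0$ under (F1) and $\eps_*=\infty$ under (F2). For $\eps>0$ put
\[
\kappa=\eps^{p-1},\qquad F_\eps(s)=\eps^{-p}F(\eps s).
\]
In both cases $\kappa\to0$ as $\eps\to\eps_*$. The state $\eps z$ solves \eqref{mod} with the signal $\eps h$ if and only if
\begin{equation}\label{scaled}
\p_tz=-iDz+ih\cdot Q-i\kappa\beta F_\eps(D^{-1}\re z).
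\end{equation}

\begin{lemma}\label{scale}
For $\kappa\le1$ we have $|F_\eps(s)|\le C(1+|s|^3)$. Hence the maps $F_\eps:H^1\to L^2$ are uniformly bounded on bounded sets. If $\eps_k\to\eps_*$ and $u_k\to u$ in $H^1$, then $F_{\eps_k}(u_k)\to F_0(u)$ in $L^2$.
\end{lemma}
\begin{proof}
We have $|F(s)|\le C(|s|^p+|s|^3)$ under (F1) and $|F(s)|\le C(1+|s|^p)$ under (F2). This gives the bound. In both cases $F_\eps\to F_0$ locally uniformly. Every subsequence of $u_k$ has a further subsequence that converges almost everywhere with a majorant in $L^6$, so dominated convergence applies.
\end{proof}

\section{The nonlinear responses}\label{sec-res}
Let $(\Omega_i,\rho_i,\sigma_i,a_i)$, $i=1,2$, be two media with $\omega\subset\Omega_1\cap\Omega_2$. We say that they \emph{have the same data} if there is $\delta\in(0,\infty]$ such that $\Lambda_1h=\Lambda_2h$ on the common interval of existence whenever $\sup|h|<\delta$. Under (F2) we require $\delta=\infty$. Throughout this section we assume that the two media have the same data.

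We regard a pair of functions $u=(u_1,u_2)$ as one function on the disjoint union $\Omega_1\sqcup\Omega_2$. Thus $L=L_1\oplus L_2$, $\beta=(\beta_1,\beta_2)$, $Q_j=(q_j/\rho_1,q_j/\rho_2)$, and so on. Section \ref{sec-lin} and Lemma \ref{scale} apply to the union without change. Solving \eqref{mod} on the union means solving it in both media with the same signal.

\subsection{Reachable states}
Consider a solution of \eqref{mod} on $[0,T]$ starting from rest. We call it admissible if the signal
\[
\tilde h=h-\big(\textstyle\int q_0u_1\,dx,\,0,0,0\big)
\]
satisfies $\sup|\tilde h|<\delta$. Let $\cR$ be the set of final states of all admissible solutions. It contains $0$.

\begin{lemma}\label{sameenergy}
At every state in $\cR$, the left side of \eqref{energy} has the same value in the two media.
\end{lemma}
\begin{proof}
The function $u_1$ solves \eqref{eq} in the first medium with the signal $\tilde h$, which we extend by zero after time $T$. Let $\tilde u_2$ solve \eqref{eq} in the second medium with the same signal. As long as it exists in $[0,T]$, we have $\int q_j\tilde u_2\,dx=\int q_ju_1\,dx$ for all $j$. The case $j=0$ shows that $\tilde u_2$ solves \eqref{mod} with the signal $h$, so $\tilde u_2=u_2$. In particular $\tilde u_2$ exists on all of $[0,T]$. Hence the right side of \eqref{energy} is the same in the two media.
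\end{proof}

We measure how well a state can be reached in the weakly nonlinear limit by
\[
d(z)=\limsup_{\eps\to\eps_*}\ \dist(z,\eps^{-1}\cR).
\]
The function $d$ is $1$-Lipschitz and $d(0)=0$. We shall use the following observation twice. Start \eqref{scaled} at a state in $\eps^{-1}\cR$, and suppose that the signal and the solution stay bounded independently of $\eps$. Then for $\eps$ near $\eps_*$ the final state again lies in $\eps^{-1}\cR$, whatever the length of the time interval. Indeed, under (F1) the new part of $\tilde h$ is $O(\eps)$, and under (F2) there is no constraint.

Our main object is the closed convex cone
\[
\cL=\{\ell\in L^2:\ d(z+s\ell)\le d(z)\ \text{ for all }z\in L^2,\ s\ge0\}.
\]

\begin{lemma}\label{space}
The cone $\cL$ is a complex subspace, invariant under bounded functions of $D$, and it contains $Q_0,\dots,Q_3$ and $1$. For $\ell=(\ell_1,\ell_2)\in\cL$ we have $d(\,\cdot+\ell)=d$ and $\|\ell_1\|=\|\ell_2\|$.
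\end{lemma}
\begin{proof}
Fix $z$, a time $T$ and a bounded signal $h$. Choose $z_\eps\in\eps^{-1}\cR$ with $\limsup\|z_\eps-z\|=d(z)$, and solve \eqref{scaled} starting from $z_\eps$. By Lemma \ref{scale} and a continuity argument, for small $\kappa$ the solution exists on $[0,T]$ and differs from the linear solution by $O(\kappa)$. Therefore
\begin{equation}\label{linmove}
d\Big(e^{-iTD}z+i\int_0^Te^{-i(T-t)D}h(t)\cdot Q\,dt\Big)\le d(z).
\end{equation}
Taking $h=0$, we see that $t\mapsto d(e^{-itD}z)$ is nonincreasing. It is constant, because $e^{-it_kD}z\to z$ for some $t_k\to\infty$. It follows that $e^{-itD}\cL\subset\cL$, and Lemma \ref{cone} applies. Since $-\ell\in\cL$ whenever $\ell\in\cL$, we get $d(\,\cdot+\ell)=d$.

Next take $h_j=s/T$ in \eqref{linmove}, with the other components zero, and let $T\to0$. This gives $iQ_j\in\cL$. Hence $Q_j\in\cL$ and $1=L^{-1}Q_0\in\cL$.

Finally, if $\ell\in\cL$ then $d(\ell)=0$, so there are $z_\eps\to\ell$ with $\eps z_\eps\in\cR$. Apply Lemma \ref{sameenergy} to $\eps z_\eps$ and divide by $\eps^2$. Since $\eps^{-2}|W(\eps s)|\le C\kappa(1+s^4)$, the limit is $\|\ell_1\|^2=\|\ell_2\|^2$.
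\end{proof}

Let $X$ be the space of real elements of $\cL$. It is closed and invariant under each $\Pi_\lambda$, so it is the closed span of the eigenfunctions that it contains.

\subsection{Long time averaging}
Let $\cV$ be the real vector space spanned by the real and imaginary parts of the waves
\[
e^{-i\lambda t}\phi\quad(\phi\in X,\ D\phi=\lambda\phi),\qquad\qquad e^{-i\nu t}\psi_\nu\quad(|\nu|\le\lambda_0/2).
\]
It contains the constant $1$. Each $V\in\cV$ is a trigonometric polynomial with coefficients in $H^1\cap L^\infty$. It solves $\p_t^2V+LV=h_V\cdot Q$ for a bounded signal $h_V$. Its state $Y=DV+i\p_tV$ is almost periodic, and $Y(0)\in\cL$ by Lemma \ref{space}. By the Weierstrass theorem, $\beta G(V)$ is almost periodic for every continuous function $G$.

\begin{prop}\label{average}
For every $V\in\cV$ we have $\cM(\beta F_0(V))\in\cL$.
\end{prop}
\begin{proof}
Put $\ell=-i\cM(\beta F_0(V))$, and fix $z\in L^2$ and $s>0$. We must show that $d(z+s\ell)\le d(z)$. To do so we add a large multiple of $V$, let the nonlinearity act for a long time, and then remove the multiple.

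By Lemma \ref{scale} there is $C_V$ such that $\|\beta F_\eps(V(t)+w)\|\le C_V$ for all $t$, whenever $\|Dw\|\le1$ and $\kappa\le1$. Let $R=2\|z\|+1+2sC_V$. For $N>R$ put
\[
e(N)=\limsup_{\eps\to\eps_*}\ \sup\big\{\|\beta F_\eps(V(t)+w)-\beta F_0(V(t))\|:\ t\in\R,\ \|Dw\|\le R/N\big\}.
\]
The values of $V$ form a precompact subset of $H^1$, so Lemma \ref{scale} gives $e(N)\to0$ as $N\to\infty$.

Fix $N$. Since $d(z+NY(0))=d(z)$, we can choose $z_\eps\in\eps^{-1}\cR$ with
\[
\limsup_{\eps\to\eps_*}\|z_\eps-NY(0)-z\|=d(z)\le\|z\|.
\]
Solve \eqref{scaled} with the signal $Nh_V$, starting from $z_\eps$, and write the solution as $NY(t)+e^{-itD}r(t)$. Using $F_\eps(N\,\cdot)=N^pF_{N\eps}$, we find
\begin{equation}\label{slow}
r'(t)=-i\kappa N^pe^{itD}\beta F_{N\eps}\big(V(t)+N^{-1}D^{-1}\re(e^{-itD}r(t))\big).
\end{equation}
For $\eps$ near $\eps_*$ we have $\|r(0)\|\le2\|z\|+1$, and $\|r'\|\le\kappa N^pC_V$ as long as $\|r\|\le N$. Hence the solution exists for $\kappa N^pt\le2s$ and satisfies $\|r(t)\|\le R$ there.

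By almost periodicity we can choose $T=T_\eps$ within a bounded distance of $s/(\kappa N^p)$ such that
\[
N\|Y(T)-Y(0)\|+\|(e^{-iTD}-I)(z+s\ell)\|\le1/N .
\]
Then $T\to\infty$ and $\kappa N^pT\to s$ as $\eps\to\eps_*$. Integrating \eqref{slow} and using \eqref{mean}, we get
\[
\limsup_{\eps\to\eps_*}\|r(T)-r(0)-s\ell\|\le s\,e(N).
\]
The final state $NY(T)+e^{-iTD}r(T)$ lies in $\eps^{-1}\cR$. Comparing it with $NY(0)+z+s\ell$, we obtain
\[
d(z+s\ell)=d(NY(0)+z+s\ell)\le d(z)+s\,e(N)+1/N .
\]
Now let $N\to\infty$.
\end{proof}

\subsection{Products of eigenfunctions}
The next lemma is the only place where we use that $F_0$ is not a polynomial.

\begin{lemma}\label{products}
If $m\ge1$ and $V_1,\dots,V_m\in\cV+i\cV$, then $\cM(\beta V_1\cdots V_m)\in\cL$.
\end{lemma}
\begin{proof}
Let $\chi\in C_0^\infty(\R)$ be real and put $G(s)=\int F_0(s+\tau)\chi(\tau)\,d\tau$. If $V\in\cV$, then $sV+\tau\in\cV$ for all real $s$ and $\tau$. Integrating Proposition \ref{average} in $\tau$ gives $\cM(\beta G(sV))\in\cL$. Differentiating $m$ times at $s=0$ gives $G^{(m)}(0)\cM(\beta V^m)\in\cL$. Both operations are legitimate, because $V$ is bounded and so the Riemann sums and difference quotients converge uniformly in $(t,x)$. The distribution $F_0^{(m)}$ is not zero, so we can choose $\chi$ with $G^{(m)}(0)\ne0$. The lemma follows by polarization and complex linearity.
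\end{proof}

We can now describe $X$ completely.

\begin{theorem}\label{algebra}
There is a $\sigma$-algebra $\cG$ on $\Omega_1\sqcup\Omega_2$ such that $X$ consists of all real $\cG$-measurable functions in $L^2$. Moreover, $X$ contains $\beta,Q_0,\dots,Q_3$, is invariant under bounded real functions of $D$, and $\|f_1\|=\|f_2\|$ for all $(f_1,f_2)\in X$.
\end{theorem}
\begin{proof}
Let $\phi_1,\dots,\phi_m\in X$, $m\ge0$, satisfy $D\phi_j=\lambda_j\phi_j$, and let $\lambda$ be any eigenvalue of $D$. For large $k$ put $\nu=(\lambda-\sum_j\lambda_j)/k$. Apply Lemma \ref{products} to the waves $e^{-i\lambda_jt}\phi_j$ together with $k$ copies of $e^{-i\nu t}\psi_\nu$. Their product has frequency $\lambda$, so by \eqref{mean}
\[
\Pi_\lambda(\beta\phi_1\cdots\phi_m\psi_\nu^k)\in X .
\]
Let $k\to\infty$, use Lemma \ref{clock}, and sum over $\lambda$. We get $\beta\phi_1\cdots\phi_m\in X$. Thus $\beta\cA\subset X$, where $\cA$ is the real algebra generated by $1$ and the eigenfunctions in $X$.

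Let $\cG$ be generated by $\cA$ and the null sets. Then $X\subset L^2(\cG)$. In particular $\beta$ is $\cG$-measurable, because $\beta\in X$. Since $\cA$ is a unital algebra of bounded functions, it is dense in $L^2(\cG)$ by the monotone class theorem. If $g\in L^2(\cG)$ is orthogonal to $X$, then $\beta g\in L^2(\cG)$ is orthogonal to $\cA$. Hence $\beta g=0$, and $g=0$ because $\beta\ne0$ almost everywhere. So $X=L^2(\cG)$. The other statements are in Lemma \ref{space}.
\end{proof}

\section{Quotients of a medium}\label{sec-quo}
Theorem \ref{algebra} leaves open the possibility that several points of one medium cannot be told apart. We exclude this now, working in a single medium.

We say that $\sigma$ has \emph{piecewise continuous anisotropy} if $\sigma=\gamma A$, where $\gamma$ is a measurable scalar bounded above and below by positive constants, and the matrix $A$ has the following property. There are finitely many disjoint connected open sets $\mathcal O_k\subset\Omega$, covering $\Omega$ up to a null set, on each of which $A$ is uniformly continuous. Moreover, the set $\Omega'$ of points of $\Omega$ lying in at most two of the closures $\overline{\mathcal O}_k$ is connected. Every scalar $\sigma$ qualifies, with $A=I$.

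\begin{theorem}\label{rigid}
Let $\sigma$ have piecewise continuous anisotropy. Let $E$ be the conditional expectation in $L^2(\Omega,\mu)$ with respect to a $\sigma$-algebra containing all Borel subsets of $\omega$. Suppose that $EH^1\subset H^1$ and $\cE(Eu,v)=\cE(u,Ev)$ for $u,v\in H^1$. Then $E$ is the identity.
\end{theorem}

The proof occupies the rest of this section.

\subsection{The fibers}
Put $\Gamma(u,v)=\rho^{-1}\sigma\nabla u\cdot\nabla v$ and $\Gamma(u)=\Gamma(u,u)$. For $g,u,v$ in the algebra $H^1\cap L^\infty$, the product rule gives
\begin{equation}\label{carre}
2\int g\,\Gamma(u,v)\,d\mu=\cE(gu,v)+\cE(gv,u)-\cE(g,uv).
\end{equation}

\begin{lemma}\label{grad}
For $u\in H^1\cap L^\infty$ we have $\Gamma(Eu)^{1/2}\le E\big(\Gamma(u)^{1/2}\big)$ almost everywhere.
\end{lemma}
\begin{proof}
Fix $v=Ev\in H^1\cap L^\infty$, and let $J(g,u)$ denote the right side of \eqref{carre}. Recall that $E(f\,Eg)=Ef\,Eg$. In each term of $J(Eg,u)$ and of $J(g,Eu)$, one argument of $\cE$ is fixed by $E$, so we may apply $E$ to the other. This shows that both expressions equal $J(Eg,Eu)$. Since $g$ is arbitrary, $E\Gamma(u,v)=\Gamma(Eu,v)$. Now take $v=Eu$. We see that $\Gamma(Eu)$ is fixed by $E$, and therefore
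\[
\Gamma(Eu)=E\Gamma(u,Eu)\le\Gamma(Eu)^{1/2}E\big(\Gamma(u)^{1/2}\big).\qedhere
\]
\end{proof}

In particular $|\nabla Eu|\le K_0E|\nabla u|$ for a constant $K_0$. Since $\Omega$ is a connected Lipschitz domain, there is $K\ge1$ such that every function with $|\nabla u|\le K_0$ is $K$-Lipschitz on $\overline\Omega$. Hence $\Lip(Eu)\le K\Lip(u)$, and by approximation $E$ maps $C(\overline\Omega)$ to itself. So there are probability measures $\pi_y$ on $\overline\Omega$, weakly continuous in $y\in\overline\Omega$, with
\[
Eu(y)=\int u\,d\pi_y .
\]
This holds for all $y$ if $u$ is continuous, and for almost all $y$ if $u$ is bounded and Borel.

Define the \emph{fiber} $[y]=\{y':\pi_{y'}=\pi_y\}$. The fibers are the classes of a closed equivalence relation. For continuous $u$, the function $(Eu-Eu(y))^2$ is fixed by $E$ and vanishes at $y$, so it vanishes on $\supp\pi_y$. Hence $\supp\pi_y\subset[y]$. Let
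\[
S=\{y\in\overline\Omega:\pi_y=\delta_y\},\qquad Z=\overline\Omega\setminus S .
\]
The set $S$ is closed. It contains $\omega$, because $\chi_\omega Eu=E(\chi_\omega u)=\chi_\omega u$. Our goal is to show that $Z$ is empty.

\begin{lemma}\label{fibers}
\textup{(1)} If $\xi\in S$, then $\supp\pi_y\subset\overline B(\xi,K|y-\xi|)$ for all $y$.

\textup{(2)} There is $\theta<1$ such that $[y]=\{y\}$ whenever $\pi_y$ has an atom of mass greater than $\theta$.
\end{lemma}
\begin{proof}
(1) Let $u=|\cdot-\xi|^k$ with $k\ge2$. By H\"older's inequality, $|\nabla Eu|\le K_0k(Eu)^{1-1/k}$. So $(Eu+\eta)^{1/k}$ is $K$-Lipschitz for every $\eta>0$. Since $Eu(\xi)=0$, we get $Eu(y)^{1/k}\le K|y-\xi|$. Let $k\to\infty$.

(2) Suppose that $m=\pi_y(\{y_1\})\ge3/4$ and that $[y]$ contains a point $y_2\ne y_1$. Let $u_r=(1-|\cdot-y_1|/(4Kr))_+$. Then $Eu_r(y_2)\ge3/4$ and $\Lip(Eu_r)\le1/(4r)$, so $Eu_r\ge1/2$ on $B(y_2,r)$. Choose a continuous $w$ with $0\le w\le1$, $w(y_1)=0$ and $w=1$ near $y_2$. Then $Ew(y_1)\le1-m$. As $r\to0$,
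\[
\tfrac12\mu(B(y_2,r))\le\langle w,Eu_r\rangle=\langle Ew,u_r\rangle\le(1-m+o(1))\,\mu(B(y_1,4Kr)).
\]
Small balls of radius $r$ centered in $\overline\Omega$ have $\mu$-measure uniformly comparable to $r^3$. Hence $1-m\ge c_0$ for a constant $c_0>0$, and we take $\theta=\max(3/4,1-c_0)$.
\end{proof}

By (2), $S$ is exactly the set of points whose fiber is a single point. So $Z$ is a union of fibers, and for $y\in Z$ all atoms of $\pi_y$ have mass at most $\theta$.

\subsection{A volume comparison}
Let $S^\circ$ be the interior of $S\cap\Omega$. In this subsection we fix a point $y_0\in\Omega$ in the closure of $S^\circ$. We assume that $A|_Z$, after a change on a null set, has a limit at $y_0$. We shall prove that $y_0\in S^\circ$.

After a linear change of variables the limit is $I$. This changes $K$ but not $\theta$. Choose $\eta>0$ with $\theta_1=(1+\eta)^6\theta<1$. Choose a ball $B_0=B(y_0,R)\Subset\Omega$ such that, at all points of $Z\cap B_0$,
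\[
(1+\eta)^{-1}c|\nabla u|\le\Gamma(u)^{1/2}\le(1+\eta)c|\nabla u|,\qquad c=(\gamma/\rho)^{1/2}.
\]
Here and below we fix Borel representatives of all functions. We write $f'$ for the derivative of a map $f$ and $|f'|$ for its operator norm.

\begin{lemma}\label{volume}
Let $f:\overline\Omega\to\R^3$ be Lipschitz and let $\bar f=Ef$. Let $O\subset Z$ and $O'\subset B_0$ be open sets with $\supp\pi_y\subset O'$ for all $y\in O$. Then
\[
|\bar f(O)|\le\theta_1\int_{Z\cap O'}|f'|^3\,dy .
\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{grad} to $v\cdot f$ for a countable dense set of unit vectors $v$. For almost every $y\in Z\cap B_0$ with $\supp\pi_y\subset B_0$, we get $c(y)|\bar f'(y)|\le(1+\eta)^2\int c|f'|\,d\pi_y$. By Jensen's inequality,
\begin{equation}\label{jac}
c(y)^3|\det\bar f'(y)|\le(1+\eta)^6\int g\,d\pi_y,\qquad g=c^3|f'|^3 .
\end{equation}
By the area formula, for almost every $x$ the set $\bar f^{-1}(x)$ is finite, avoids the null set excluded in \eqref{jac}, and consists of points where $\det\bar f'\ne0$. Let such an $x$ equal $\bar f(y)$ with $y\in O$. Since $\bar f$ is constant on fibers, $\supp\pi_y$ is a finite subset $\{y_j\}$ of $\bar f^{-1}(x)\cap Z\cap O'$. As $\pi_{y_j}=\pi_y$ has atoms of mass at most $\theta$, \eqref{jac} gives
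\[
0<c(y_j)^3|\det\bar f'(y_j)|\le\theta_1\sum_kg(y_k)\quad\text{for every }j.
\]
It follows that $\sum_j|f'(y_j)|^3/|\det\bar f'(y_j)|\ge1/\theta_1$. Integrate over $x\in\bar f(O)$ and use the area formula again.
\end{proof}

\begin{prop}\label{local}
The point $y_0$ belongs to $S^\circ$.
\end{prop}
\begin{proof}
Let $\varphi(r)=|Z\cap B(y_0,r)|$. We first show that $\varphi(r)=O(r^6)$.

Let $B_1=B(y_0,R/(2K))$ and $O=Z\cap B_1$. Since $y_0\in S$, Lemma \ref{fibers}(1) gives $\supp\pi_y\subset B_0$ for $y\in B_1$. The union of the fibers meeting $\p B_1$ is compact and does not contain $y_0$. So it misses a ball $B(y_0,2r_0)\subset B_1$.

Take $\xi\in S^\circ\cap B(y_0,r_0)$. Let $f$ be a Lipschitz map that equals the inversion $(y-\xi)/|y-\xi|^2$ outside a small ball about $\xi$ compactly contained in $S^\circ\cap B(\xi,r_0)$. Every point of $\p O$ lies either in $S$, where $\bar f=f$, or in $\p B_1$, where $|f|\le1/r_0$ and $|\bar f|\le1/r_0$. Let $x\in f(Z\cap B(\xi,r_0))$. Then $|x|>1/r_0$, and $f$ is injective on $\overline O$. So the linear homotopy from $f$ to $\bar f$ avoids $x$ on $\p O$, and
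\[
\deg(\bar f,O,x)=\deg(f,O,x)=\pm1 .
\]
Thus $x\in\bar f(O)$. On $Z$ we have $|f'|^3=|\det f'|=|y-\xi|^{-6}$, so Lemma \ref{volume} yields
\[
\int_{Z\cap B(\xi,r_0)}\frac{dy}{|y-\xi|^6}\le\theta_1\int_{Z\cap B_0}\frac{dy}{|y-\xi|^6}\le\theta_1\int_{Z\cap B(\xi,r_0)}\frac{dy}{|y-\xi|^6}+\frac{|B_0|}{r_0^6}.
\]
The integrals are finite because $\xi\in S^\circ$. Hence the left side is bounded independently of $\xi$. Letting $\xi\to y_0$ and using Fatou's lemma, we obtain $\varphi(r)\le Cr^6$ for $r\le r_0$.

Next we show that $\varphi$ vanishes near zero. Let $r\le r_0$, $t=\varphi(r)^{1/3}$ and $l=(K+1)t$, and suppose that $0<2l<r$. If $|y-y_0|\le r-l$, then the ball $B(y,t)\subset B(y_0,r)$ has volume greater than $\varphi(r)$, so it meets $S$. By Lemma \ref{fibers}(1), $\supp\pi_y\subset B(y,l)$. Now take $f(y)=y$, $O=Z\cap B(y_0,r-l)$ and $O'=B(y_0,r)$. On $\p O$ either $\bar f(y)=y$, or $|y-y_0|=r-l$ and $|\bar f(y)-y|<l$. The degree argument shows that $\bar f(O)$ contains $Z\cap B(y_0,r-2l)$. By Lemma \ref{volume},
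\[
\varphi\big(r-2(K+1)\varphi(r)^{1/3}\big)\le\theta_1\varphi(r).
\]
Choose $r_1$ small and put $r_{k+1}=r_k-2(K+1)\varphi(r_k)^{1/3}$. By induction $\varphi(r_k)\le\theta_1^{k-1}\varphi(r_1)$ and $r_k\ge r_1/2$, because the decrements add up to at most $C'\varphi(r_1)^{1/3}\le C''r_1^2<r_1/2$. Thus $\varphi(r_1/2)=0$. Since $Z$ is open in $\overline\Omega$, it misses $B(y_0,r_1/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Proposition \ref{local}, $S^\circ\cap\mathcal O_k$ is closed in $\mathcal O_k$. So each $\mathcal O_k$ that meets $S^\circ$ lies in $S^\circ$. Now let $y_0\in\Omega'$ lie in the closure of $S^\circ$. A small ball about $y_0$ meets at most two of the $\mathcal O_k$, and one of these meets $S^\circ$. In this ball, $Z$ is therefore contained in a single $\mathcal O_k$ up to a null set, and Proposition \ref{local} gives $y_0\in S^\circ$. The set $\Omega'$ is connected and dense in $\Omega$, and $\omega\subset S^\circ$. Hence $S=\overline\Omega$.
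\end{proof}

\section{The inverse problem}\label{sec-inv}
We recall that the coefficients of a medium are only bounded and measurable, and that $a\ne0$ almost everywhere. Equality of data was defined at the start of Section \ref{sec-res}.

\begin{theorem}\label{main}
Let $F$ satisfy \textup{(F1)} or \textup{(F2)}, and let $(\Omega_i,\rho_i,\sigma_i,a_i)$, $i=1,2$, be two media with the same data.
\begin{enumerate}
\item If $\sigma_1$ and $\sigma_2$ are scalar, then $\Omega_1=\Omega_2$, and $\rho_1=\rho_2$, $\sigma_1=\sigma_2$, $a_1=a_2$ almost everywhere.
\item If $\sigma_1$ and $\sigma_2$ have piecewise continuous anisotropy, then there is a bi-Lipschitz homeomorphism $\Phi:\overline\Omega_1\to\overline\Omega_2$, equal to the identity on $\omega$, such that almost everywhere
\begin{equation}\label{gauge}
\rho_2\circ\Phi=\frac{\rho_1}{|\det\Phi'|},\qquad\sigma_2\circ\Phi=\frac{\Phi'\sigma_1\Phi'^{\,T}}{|\det\Phi'|},\qquad a_2\circ\Phi=\frac{a_1}{|\det\Phi'|}.
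\end{equation}
\end{enumerate}
\end{theorem}

Conversely, a change of variables in the weak form of \eqref{eq} shows that media related as in (2) have the same data.

\begin{proof}
We begin with (2). By Theorem \ref{algebra}, $X$ is the graph of an isometry $U:X_1\to X_2$ between closed subspaces $X_i\subset L^2(\Omega_i,\mu_i)$. Here $X_i=L^2(\cF_i)$, where $\cF_i$ is the trace of $\cG$ on $\Omega_i$. The function $Q_0$ is positive exactly on $\omega$, and $Q_j/Q_0=x^j$ there. So $\cF_i$ contains all Borel subsets of $\omega$.

The orthogonal projection $E_i$ onto $X_i$ is the conditional expectation with respect to $\cF_i$. It commutes with $D_i$ and fixes $Q_0$. Since
\begin{equation}\label{form}
\cE_i(u,v)=\langle D_iu,D_iv\rangle-\langle u,Q_0\rangle\langle v,Q_0\rangle ,
\end{equation}
$E_i$ satisfies the hypotheses of Theorem \ref{rigid}. Therefore $X_i=L^2(\Omega_i,\mu_i)$, and $U$ is unitary.

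By Theorem \ref{algebra} we have $UD_1=D_2U$, $U\beta_1=\beta_2$ and $U(q_j/\rho_1)=q_j/\rho_2$. By \eqref{form}, $U$ maps $H^1$ onto $H^1$ and $\cE_2(Uu,Uv)=\cE_1(u,v)$. Moreover, since $X=L^2(\cG)$,
\begin{equation}\label{borel}
U\,\Theta(f^1,\dots,f^k)=\Theta(Uf^1,\dots,Uf^k)
\end{equation}
for all $f^j\in L^2(\Omega_1)$ and all bounded Borel functions $\Theta$. In particular $U1=1$, and $U$ preserves the $L^\infty$ norm and products of bounded functions.

Define $\Phi=(\Phi^1,\Phi^2,\Phi^3)$ by $\Phi^j=U^{-1}x^j\in H^1\cap L^\infty$. From \eqref{carre} we get
\begin{equation}\label{gam}
\Gamma_1(\Phi^j,\Phi^k)=U^{-1}\Gamma_2(x^j,x^k)=U^{-1}(\sigma_2^{jk}/\rho_2).
\end{equation}
The right side is bounded, so $\Phi$ is Lipschitz. By \eqref{borel}, $U^{-1}g=g\circ\Phi$ for bounded Borel functions $g$ on $\R^3$. Hence $\Phi$ pushes $\mu_1$ forward to $\mu_2$, and it maps $\overline\Omega_1$ into $\overline\Omega_2$. In the same way $\Psi=(Ux^j)_j$ is a Lipschitz map from $\overline\Omega_2$ to $\overline\Omega_1$. We have $\Psi\circ\Phi=U^{-1}\Psi=x$, and likewise $\Phi\circ\Psi=x$. So $\Phi$ is a bi-Lipschitz homeomorphism.

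The three relations in \eqref{gauge} now follow, in order, from $\Phi_*\mu_1=\mu_2$, from \eqref{gam}, and from $\beta_1=\beta_2\circ\Phi$. Finally, $q_j/\rho_1=(q_j/\rho_2)\circ\Phi$ for $j=0,\dots,3$. Dividing by the relation for $j=0$ shows that $\Phi(x)=x$ on $\omega$. This proves (2).

If $\sigma_1$ and $\sigma_2$ are scalar, then \eqref{gauge} shows that $\Phi'\Phi'^{\,T}$ is a multiple of $I$ almost everywhere. Thus $\Phi$ is $1$-quasiconformal on $\Omega_1$. By Liouville's theorem in the form proved by Gehring \cite{Ge}, such a map of a domain in $\R^3$ is the restriction of a M\"obius transformation. As $\Phi$ fixes $\omega$ pointwise, it is the identity. This proves (1).
\end{proof}

\begin{remark}
The structure of $\sigma_i$ was used only to show that $X_i^\perp=0$. This space is invariant under the Neumann operator and consists of functions vanishing on $\omega$. So \textup{(2)} also holds for arbitrary measurable matrices $\sigma_i$, provided that no Neumann eigenfunction vanishes on $\omega$. We do not know whether this proviso can be dropped.
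\end{remark}

\begin{remark}
Under \textup{(F1)} with $p=2$, one may add to \eqref{eq} a term $b(x)u^2$ with an arbitrary unknown $b\in L^\infty$, and the conclusions for $\Omega,\rho,\sigma,a$ remain true. Indeed, Proposition \ref{average} then holds for $\beta F_0(V)+(b/\rho)V^2$. The extra term disappears in Lemma \ref{products} for $m\ge3$, and only large $m$ is used. The argument does not determine $b$.
\end{remark}

We end with analytic nonlinearities. For these it is enough to know the responses to finitely many interacting small waves, of all orders. The corollary applies for example to $F(s)=s^2(1+s^2)^{-3/4}$.

\begin{cor}\label{analytic}
Let $F$ satisfy \textup{(F2)} and be real analytic with bounded derivative. Suppose that
\[
\p_\eps^k\Lambda_1(\eps h)(t)\big|_{\eps=0}=\p_\eps^k\Lambda_2(\eps h)(t)\big|_{\eps=0}
\]
for all $k\ge1$, $t>0$ and $h\in C_0^\infty((0,\infty);\R^4)$. Then both conclusions of Theorem \ref{main} hold.
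\end{cor}
\begin{proof}
Since $F$ is Lipschitz, solutions are global and depend continuously on $h\in L^1(0,T)$. So it suffices to show that, in each medium, $\Lambda(\eps h)(t)$ is real analytic in $\eps\in\R$ for $h$ as in the statement. The two media then have the same data, with $\delta=\infty$.

Fix $T$. Let $G$ be the causal inverse of $\p_t^2+L_0$ on $[0,T]$, and let
\[
\cY=\{u\in C([0,T];L^\infty)\cap C^1([0,T];L^2):\ u(0)=0\}.
\]
If $g\in C^1([0,T];L^2)$ and $g(0)=0$, then $\p_tGg=G\p_tg$. Hence $Gg$ is $C^1$ in $H^1$ and $C^2$ in $L^2$, and $Gg\in\cY$ by \eqref{sup}. The solution with the signal $\eps h$ satisfies
\begin{equation}\label{fixed}
u+G(\beta F(u))=\eps\,G(h\cdot Q).
\end{equation}
As $F'$ is bounded, $F(u)$ is $C^1$ in $L^2$. So $u\in\cY$, and $u$ is $C^1$ in $H^1$.

The space $\cY$ is a Banach algebra, and Cauchy's estimates for $F$ show that the left side of \eqref{fixed} is a real analytic map of $\cY$ to itself. Its derivative at $u$ is $v\mapsto v+G(\beta F'(u)v)$. For $w\in\cY$, the Volterra equation $v+G(\beta F'(u)v)=w$ has a unique solution $v\in C([0,T];L^2)$. By the equation, $v$ is $C^1$ in $L^2$ and continuous in $L^6$. Then $F'(u)v$ is $C^1$ in $L^2$, so $v\in\cY$. The derivative is therefore invertible, and the analytic inverse function theorem completes the proof.
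\end{proof}

\end{document}
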